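\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\tf}{\mathfrak t}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}

\begin{document}
\title[Compactly supported Ricci curvature]{Compactly Supported Ricci Curvature and Euclidean Volume Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete manifolds with nonnegative Ricci curvature and Euclidean volume growth which are Ricci-flat outside a compact set but are not Ricci-flat. They exist in dimension $4$, where they are ALE, and in all dimensions $\geq 6$, where they are asymptotically conical. Hence no rate of decay yields a gap theorem for the Ricci tensor. The Ricci curvature of the examples is pointwise pinched, and the construction answers the noncollapsed case of the pinching problem of Hamilton and Ni negatively in all dimensions $\geq 4$.
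\end{abstract}

\maketitle

\section{\bf Introduction}

A Riemannian manifold $(Z^n,g)$ is called \emph{Ricci-pinched} if $\Rc\geq\varepsilon R\,g\geq0$ for some constant $\varepsilon>0$, where $R$ is the scalar curvature. It has \emph{Euclidean volume growth} if its balls of radius $r$ have volume at least $cr^n$ for some $c>0$. Two kinds of rigidity theorems forbid a small amount of positive curvature on an open manifold. Gap theorems assume that the curvature decays quickly. For instance, R. Greene and H. Wu (\cite{GW82}) proved that a complete open manifold of dimension $\geq3$ with nonnegative sectional curvature is Euclidean if it is simply connected at infinity and flat outside a compact set. Pinching theorems assume instead that the curvatures at each point are comparable. Hamilton's conjecture (\cite[Conjecture 3.39]{CLN06}) that complete Ricci-pinched $3$-manifolds are flat or compact was established through the work of B.L. Chen and X.P. Zhu (\cite{CZ00}), J. Lott (\cite{Lo19}), A. Deruelle, F. Schulze, and M. Simon (\cite{DSS22}), and M.C. Lee and P. Topping (\cite{LT22}).

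In higher dimensions the conclusion to expect from a hypothesis on $\Rc$ is Ricci-flatness. For pinching this problem is due to Hamilton and L. Ni (see \cite[Problem 1.3]{Ni25}). The case of Euclidean volume growth is central, since the Ricci flow proof in dimension $3$ proceeds by reduction to it. In this case Deruelle, Schulze, and Simon (\cite{DSS24}) proved flatness in all dimensions under the stronger PIC1 pinching, and they also raised the question for Ricci pinching. The volume assumption in their theorem was removed in \cite{DLSST26}. For K\"ahler manifolds the pinching problem was answered positively by Y. Deng and R. Ji (\cite{DJ26}; see also \cite{LN26}), and noncollapsed Ricci-pinched ancient flows are studied in \cite{DWZ26}.

Here we consider complete manifolds with $\Rc\geq0$ and Euclidean volume growth, and ask whether fast decay of $\Rc$, or pinching, forces $\Rc=0$. The answer is negative even if $\Rc$ is pinched and has compact support.

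To state the result, let $p,q$ be coprime integers with $1<q<p-1$, and let $\Gamma\subset{\rm U}(2)$ be generated by $\operatorname{diag}(e^{2\pi i/p},e^{2\pi iq/p})$. Let $M$ be the smooth $4$-manifold underlying the minimal resolution of $\C^2/\Gamma$. Let $N$ be either a point or a closed connected Einstein manifold of positive scalar curvature.

\vskip .3cm
\noindent{\bf Main Theorem.} {\em For all such $M$ and $N$ the following hold.

\vskip .1cm
\noindent $($a$)$ There is a complete Ricci-pinched metric on $M\times N$ whose Ricci tensor is positive definite on a nonempty bounded open set and vanishes outside it. The metric is asymptotic to the Ricci-flat cone over $(S^3/\Gamma)\times N$. When $N$ is a point it is ALE of order $4$.

\noindent $($b$)$ There are complete Ricci-pinched metrics with $\Rc>0$ everywhere, bounded curvature, and Euclidean volume growth on $M\times N$, and on $M\times\R^m$ for every $m\geq1$.}
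\vskip .3cm

Part (b) is contained in Theorems \ref{thm four}, \ref{thm bundles}, and \ref{thm cone}, which also describe the asymptotics. Part (a) follows by applying Theorem \ref{thm cutoff} to the metrics of Theorems \ref{thm four} and \ref{thm cone}.

The manifolds $M$ are simply connected and $b_2(M)$ takes every value $\geq2$. Taking $N$ to be a point or a sphere, we obtain infinitely many simply connected homotopy types in (a) for $n=4$ and for each $n\geq6$. In (b) we obtain infinitely many for each $n\geq4$. We do not obtain (a) in dimension $5$, and we do not estimate the pinching constants.

Two earlier constructions on $M$ are close to ours. S. Zhou (\cite{Zh24}) found complete metrics with $\Rc\geq0$ asymptotic to the cone over $S^3_\delta/\Gamma$ for some radius $\delta$. Such a cone is neither Ricci-flat nor Ricci-pinched when $\delta<1$. M. de Borbon and C. Spotti (\cite{dBS18}) constructed Ricci-flat K\"ahler ALE metrics with cone angles along the exceptional curves. For cyclic groups, metrics of this kind are given by the Gibbons-Hawking ansatz (\cite{GH78}), and they are our starting point.

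Parts of our argument resemble the construction of ancient Ricci flows by P. Lu and Y.K. Wang (\cite{LW17}), which builds on \cite{WZ90}. They work with connection-type metrics on torus bundles, for which the topology enters the curvature only through numerical parameters, and they control the reduced ODEs by invariant regions and differential inequalities. Both features have analogues here. Our torus fibres vary over a half-plane, and we move continuously between the parameters of an orbifold and those of $M$. In higher dimensions the end is produced by an ODE system, which we analyse in the spirit of their work.

The main obstacle is the Bianchi identity. If $\Rc$ has compact support, then $\int\langle\Rc,(\dv Y)g-L_Yg\rangle=0$ for every vector field $Y$. So a single $Y$ with $L_Yg<(\dv Y)g$, such as the dilation field of $\R^n$ for $n\geq3$, rules out examples. We overcome this by building a positive definite solution of the linearized Bianchi identity. It is assembled from families of minimal surfaces, namely holomorphic curves, and catenoids near a point where two exceptional curves meet.

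The article is arranged as follows. In \S\ref{sec setup} we record curvature formulas and describe the background metrics. In \S\ref{sec bianchi} we find the positive solution of the Bianchi identity. In \S\ref{sec four} we construct the metrics in dimension $4$ and show how to cut off their Ricci curvature. Higher dimensions are treated in \S\ref{sec higher}. The appendix shows that a conical end with rapidly decaying Ricci tensor is close to a Ricci-flat end.

\section{\bf Connection-type metrics and Gibbons-Hawking spaces}\label{sec setup}

\subsection{\bf Curvature formulas}
On a conical end with radial coordinate $r$ we use the \textbf{convention} that $u=O(r^\delta)$ means $|\nabla^ju|=O(r^{\delta-j})$ for all $j\geq0$, and similarly for $o(r^\delta)$. A manifold is \emph{asymptotic to the cone} $g_C=dr^2+r^2g_\Sigma$, with $\Sigma$ closed and connected, if the complement of a compact domain is identified with $\{r>r_0\}$ so that $g-g_C=o(1)$.

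Let $\sigma=(\sigma_1,\dots,\sigma_m)$ be a connection on a principal bundle with abelian structure group over $(B,g)$. Put $\Omega^\alpha=d\sigma_\alpha$, and let $\nu$ be a positive function on $B$. For the connection-type metric $g+\nu^2\sum\sigma_\alpha^2$, with unit vertical vectors $U_\alpha$ and horizontal vectors $Y,Y'$, O'Neill's formulas (\cite[Chapter 9]{Bes87}) give
\begin{equation}\label{eq KK}
\begin{split}
\Rc(U_\alpha,U_\beta)&=-\Big(\frac{\Delta\nu}{\nu}+(m-1)\frac{|d\nu|^2}{\nu^2}\Big)\delta_{\alpha\beta}+\frac{\nu^2}4\sum_{i,j}\Omega^\alpha_{ij}\Omega^\beta_{ij},\\
\Rc(U_\alpha,Y)&=\tfrac12\nu^{-m-1}d^*(\nu^{m+2}\Omega^\alpha)(Y),\\
\Rc(Y,Y')&=\Big(\Rc(g)-m\frac{\nabla^2\nu}\nu\Big)(Y,Y')-\frac{\nu^2}2\sum_\alpha\langle\iota_Y\Omega^\alpha,\iota_{Y'}\Omega^\alpha\rangle .
\end{split}
\end{equation}

For a symmetric $2$-tensor $T$ let $\cB T=\dv\big(\frac12(\tr T)g-T\big)$ be the Bianchi operator. For functions $\lambda$ and $u$ we have
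\begin{equation}\label{eq B rules}
\cB(\lambda T)=\lambda\,\cB T+\tfrac12(\tr T)\,d\lambda-T(\nabla\lambda,\cdot),\qquad\cB(du^2)=-(\Delta u)\,du.
\end{equation}
Let $\cR$ be the linearization of $\Rc$ at a Ricci-flat metric. Let $\Delta_L$ be the Lichnerowicz Laplacian, with the sign of $\Delta=\tr\nabla^2$, and put $\delta^*Y=\frac12L_Yg$. Then
\begin{equation}\label{eq lin}
\cR=-\tfrac12\Delta_L-\delta^*\cB,\qquad\cB\Delta_L=\Delta\cB,\qquad\cB\delta^*=-\tfrac12\Delta,\qquad\cB\cR=0.
\end{equation}
On a Ricci-flat cone of dimension $n$, for $f=f(r)$,
\begin{equation}\label{eq conf}
\cR(-fg_C)=\frac{n-1}2\Big(f''+\frac{f'}r\Big)dr^2+\frac12\Big(f''+(2n-3)\frac{f'}r\Big)r^2g_\Sigma .
\end{equation}
For $f=r^{2-a}$ the radial and tangential eigenvalues are
\begin{equation}\label{eq power}
\tfrac12(n-1)(a-2)^2r^{-a}\qquad\text{and}\qquad\tfrac12(a-2)(a-2n+2)\,r^{-a}.
\end{equation}
Both are positive when $a>2n-2$.

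\subsection{\bf The background metric}
We recall the toric description of $M$ (\cite[\S2.6]{Fu93}). Let $\tf\cong\R^2$ be the Lie algebra of the torus. Let $p/q=[e_1,\dots,e_\ell]$, with $e_j\geq2$, be the Hirzebruch-Jung continued fraction. The assumption $1<q<p-1$ says that $\ell\geq2$ and that some $e_j>2$. The fan of $M$ has primitive generators $u_0,\dots,u_{\ell+1}$ with $u_{j-1}+u_{j+1}=e_ju_j$, and consecutive generators form bases of the lattice. The vectors $u_0,u_{\ell+1}$ generate the rotations of the two factors of $\C^2$, and the others are positive rational combinations of these two.

Let $\beta$ be the linear form on $\tf$ with $\beta(u_0)=\beta(u_{\ell+1})=1$, and put $\beta_j=\beta(u_j)$. The sequence $\beta_j$ is positive, convex, and not constant. Hence
\begin{equation}\label{eq beta}
0<\beta_j<1,\qquad1\leq j\leq\ell .
\end{equation}
The vectors $v_j=u_j/\beta_j$ lie in order on the line $\beta=1$. Choose linear coordinates $(\phi,\psi)$ on $\tf$ with
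\[
\partial_\phi=\tfrac12(v_0+v_{\ell+1}),\qquad v_j-v_{j+1}=\mu_j\,\partial_\psi,\quad0\leq j\leq\ell,
\]
where the $\mu_j$ are positive integers without common factor. Put $\mu=\sum\mu_j$, and fix $z_0<\dots<z_\ell$ with $\sum\mu_jz_j=0$. On $\HH=\{(\rho,z):\rho>0\}$ define
\[
d_j=\sqrt{\rho^2+(z-z_j)^2},\qquad V=\frac12\sum_j\frac{\mu_j}{d_j},\qquad A=\frac12\sum_j\mu_j\frac{z-z_j}{d_j}.
\]
The Gibbons-Hawking metric on $\HH\times\tf$ is
\begin{equation}\label{eq GH}
g_0=V(d\rho^2+dz^2+\rho^2d\phi^2)+V^{-1}(d\psi+A\,d\phi)^2.
\end{equation}
The points $z_j$ cut the axis $\rho=0$ into open intervals $I_0,\dots,I_{\ell+1}$, listed in increasing order. On $I_j$ the function $A$ is a constant $A_j$, and $v_j=\partial_\phi-A_j\partial_\psi$ has length zero.

We use the following standard facts. Divide $\tf$ by the lattice generated by the $2\pi v_j$. The completion of (\ref{eq GH}) is then a toric hyperk\"ahler orbifold $X$. The quotient by the flow of $\partial_\psi$ is a smooth map $\pi:X\to\R^3$ with harmonic components, and $(\rho,\phi,z)$ are cylindrical coordinates on $\R^3$. The field $\partial_\phi$ preserves one complex structure $J_1$ and rotates $J_2,J_3$. The spheres $E_j=\pi^{-1}(\overline{I_j})$, $1\leq j\leq\ell$, are $J_1$-holomorphic and span $H_2(X;\R)$.

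The part $X_j$ of $X$ lying over $\HH\cup I_j\cup\{z_j\}\cup I_{j+1}$ is $\C^2/\mathbb Z_{\mu_j}$. We call this copy of $\C^2$ the $j$th \emph{chart}. The moduli of its two coordinates are functions on $\HH$, and their arguments $\theta_j,\theta_{j+1}$ are the linear coordinates on $\tf$ dual to $v_j,v_{j+1}$.

If all $z_j$ are replaced by $0$, then (\ref{eq GH}) becomes the flat metric $g_E$ of $\C^2$, with $r^2=2\mu\sqrt{\rho^2+z^2}$ and with $v_0,v_{\ell+1}$ rotating the two factors. The multipole expansions of $V$ and $A$ give
\begin{equation}\label{eq g0 exp}
g_0=g_E+(\text{a term homogeneous of degree }-4)+O(r^{-6}).
\end{equation}
Here homogeneity refers to the Cartesian components.

\subsection{\bf Varying the lattice}
A tensor on $\HH\times\tf$ is called \emph{invariant} if it is preserved by the translations of $\tf$. For positive numbers $c=(c_1,\dots,c_\ell)$ put $c_0=c_{\ell+1}=1$. Let $\Phi_{j,c}$ act trivially on $\HH$ and linearly on $\tf$, by $v_i\mapsto c_iv_i$ for $i=j,j+1$. An invariant metric $g$ is \textbf{$c$-regular} if, for each $j$, the metric $\Phi_{j,c}^*g$ extends to a smooth metric on the $j$th chart. Curvature conditions on such a metric refer to these extensions.

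A linear automorphism of $\tf$ which fixes $v_i$ has the form $(\theta_i,\theta')\mapsto(\theta_i+\lambda\theta',\lambda'\theta')$, where $\theta'$ is the other angle of a chart containing $\pi^{-1}(I_i)$. Therefore
\begin{equation}\label{eq obs}
\text{it preserves smoothness of invariant tensors along }\pi^{-1}(I_i).
\end{equation}

The $(1,\dots,1)$-regular metrics are the invariant metrics on $X$. For $c=(\beta_1,\dots,\beta_\ell)$ the map $\Phi_{j,c}$ sends $v_j,v_{j+1}$ to the lattice basis $u_j,u_{j+1}$. The charts then glue to a smooth torus manifold with the same weighted orbit space as $M$, which we identify with $M$ (\cite{OR70}). Thus a $(\beta_1,\dots,\beta_\ell)$-regular metric is a smooth metric on $M$. Since $v_0=u_0$ and $v_{\ell+1}=u_{\ell+1}$, the coordinates in (\ref{eq g0 exp}) identify the end of $M$ with that of $\C^2/\Gamma$.

\section{\bf Positive solutions of the Bianchi identity}\label{sec bianchi}

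In this section the metric is $g_0$. We give $\HH$ the quotient metric $\check g=V(d\rho^2+dz^2)$, and regard vector fields on $\HH$ as horizontal invariant vector fields, or $1$-forms, on $X$.

\subsection{\bf Anchored directions and their propagation}
Let $\mathcal C$ be the convex cone of all $\cB T$, where $T\geq0$ is a smooth invariant symmetric tensor on $X$ with compact support. A smooth vector field $Y$ on an open set $W\subset\HH$ is \emph{realizable} if $fY\in\mathcal C$ for every nonnegative $f\in C_c^\infty(W)$. For $x\in\HH$, the values at $x$ of the fields which are realizable near $x$ form a convex cone $K_x\subset T_x\HH$. A nonzero vector in the interior of $K_x$ is called \textbf{anchored}.

An anchored vector is a combination, with positive coefficients, of the values of two linearly independent realizable fields. It follows that the anchored vectors form an open subset of $T\HH$, and that any smooth vector field which is anchored at $x$ is realizable near $x$.

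Define
\[
U_\pm=\frac12\sum_j\mu_j\log\big(d_j\pm(z-z_j)\big).
\]
Then $U_++U_-=\mu\log\rho$ and $dU_+=(\frac\mu2-A)\,d\rho/\rho+V\,dz$. For fixed $\rho$ the function $U_+$ increases from $-\infty$ to $\infty$. Hence $(U_+,U_-):\HH\to\R^2$ is a diffeomorphism.

\begin{lemma}\label{lem caps}
Every $Y\in T\HH$ with $dU_+(Y)<0$ and $dU_-(Y)<0$ is anchored.
\end{lemma}

\begin{proof}
Let $\vartheta=\frac\mu2\phi+\psi$. By (\ref{eq GH}), the functions $U_+$ and $\vartheta$ are harmonic, and their differentials are orthogonal and of equal length. Put $T_0=dU_+^2+d\vartheta^2$. By (\ref{eq B rules}),
\[
\cB(\lambda T_0)=|dU_+|^2(d\lambda)^\top,
\]
where $\top$ denotes the component orthogonal to $dU_+$ and $d\vartheta$. Given a nonnegative $f\in C_c^\infty(\HH)$, written as a function of $(U_+,U_-)$, take
\[
\lambda=\int_{U_-}^\infty f(U_+,s)\,ds\geq0 .
\]
Then $\cB(\lambda T_0)=fY_+$, where $Y_+=-|dU_+|^2(\nabla U_-)^\top$.

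We check that $\lambda T_0$ is smooth on $X$ with compact support. On its support $|U_+|\leq C$ and $U_-\leq C$. These inequalities bound $\rho$ and $|z|$, and the closure of the set they define meets the axis only in $I_{\ell+1}$. Near a point of $I_{\ell+1}$ the function $U_+$ is smooth and $U_-\to-\infty$, so $\lambda$ is a smooth function of $U_+$ alone. The form $d\vartheta$ is smooth there as well, because $d\vartheta(v_{\ell+1})=0$.

So $Y_+$ is realizable, with $dU_+(Y_+)=0$ and $dU_-(Y_+)<0$. In the same way, using $\frac\mu2\phi-\psi$ and $I_0$, we find a realizable $Y_-$ with $dU_-(Y_-)=0$ and $dU_+(Y_-)<0$. The vectors in the statement form the open cone spanned by $Y_+$ and $Y_-$.
\end{proof}

The next lemma rests on the familiar fact that the tangential projection of a minimal surface is divergence-free as a measure.

\begin{lemma}\label{lem transport}
Let $0\neq v\in\tf$, and let $\gamma:[0,1]\to\HH$ be a geodesic of $|v|_{g_0}^2\,\check g$. If $\gamma'(1)$ is anchored, then so is $\gamma'(0)$.
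\end{lemma}

\begin{proof}
After subdividing, we may assume that $\gamma$ and each nearby geodesic lie in a leaf of some local foliation by geodesics. The hypothesis is an open condition, so it is enough to prove that $\gamma'(0)\in K_{\gamma(0)}$.

Let $Y$ be the $\check g$-unit tangent field of the foliation, and put $e=v/|v|$. The geodesic equation says that $\nabla_YY$ is the component of $\nabla\log|v|$ normal to $Y$. Also $\nabla_ee=-\nabla\log|v|$. For a function $\lambda\geq0$ on $\HH$, the tensor $T=\lambda(g_0-Y\otimes Y-e\otimes e)$ is nonnegative, and
\[
\cB T=\dv\big(\lambda(Y\otimes Y+e\otimes e)\big)=\big(Y\lambda+(\dv Y-Y\log|v|)\lambda\big)Y .
\]
Take a flow box around $\gamma$ with $Y=\partial_s$. The right side equals $\omega^{-1}\partial_s(\omega\lambda)\,Y$ for a positive integrating factor $\omega$.

Let $\chi(s)$ decrease from $1$ to $0$ in a short interval around the value of $s$ at $\gamma(1)$. Given $f\geq0$ supported close to $\gamma(0)$, put $\lambda=\chi\,\omega^{-1}\int_{-\infty}^s\omega f\,ds$. Then $T$ has compact support and $\cB T=fY-f_1Y$, where $f_1\geq0$ is supported close to $\gamma(1)$. There $Y$ is realizable. So $f_1Y\in\mathcal C$, and hence $fY\in\mathcal C$.
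\end{proof}

\subsection{\bf The intersection of two exceptional spheres}
The following proposition is where we use $\ell\geq2$.

\begin{proposition}\label{prop corner}
There is a nonempty open set $W\subset\HH$ such that every smooth vector field with compact support in $W$ belongs to $\mathcal C$.
\end{proposition}

\begin{proof}
We work near $z_1$, the image of $E_1\cap E_2$. Introduce $s_1,s_2>0$ by $\rho=s_1s_2$ and $z-z_1=\frac12(s_1^2-s_2^2)$. Then $d_1=\frac12|s|^2$ and $d\rho^2+dz^2=|s|^2|ds|^2$. As $s\to0$,
\[
V=\frac{\mu_1}{|s|^2}+O(1),\qquad A-A_1=\frac{\mu_1s_1^2}{|s|^2}+O(\rho^2),\qquad A_2-A=\frac{\mu_1s_2^2}{|s|^2}+O(\rho^2).
\]
We have $|v_i|^2=V\rho^2+V^{-1}(A-A_i)^2$, so $|v_i|^2$ has leading term $\mu_1s_i^2$ for $i=1,2$. Modulo functions which are smooth at $s=0$,
\[
U_+\equiv\mu_1\log s_1+\Big(\sum_{j\geq2}\mu_j\Big)\log(s_1s_2),\qquad U_-\equiv\mu_1\log s_2+\mu_0\log(s_1s_2).
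\]
Pull back by $s\mapsto\delta s$ and let $\delta\to0$. Smoothly on compact subsets of the open quadrant,
\begin{equation}\label{eq limit}
\mu_1^{-2}\delta^{-4}|v_i|^2\check g\longrightarrow s_i^2|ds|^2,\qquad dU_\pm\longrightarrow a_\pm\frac{ds_1}{s_1}+b_\pm\frac{ds_2}{s_2}.
\end{equation}
Since $\ell\geq2$, all four constants $a_\pm,b_\pm$ are positive.

The geodesic of $s_1^2|ds|^2$ which leaves $(1,1)$ in the direction $(1,-1)$ is the catenary
\[
s_1=\cosh\big(\sqrt2(1-s_2)\big)+\tfrac1{\sqrt2}\sinh\big(\sqrt2(1-s_2)\big).
\]
It reaches $s_2=0$ transversally at a point with $s_1>0$. Shortly before it does so, both limit forms in (\ref{eq limit}) are negative on its tangent vector. Hence, for small $\delta$, the geodesic of $|v_1|^2\check g$ which leaves $x=(\delta,\delta)$ in the direction $(1,-1)$ acquires a tangent vector on which $dU_+$ and $dU_-$ are negative. By Lemmas \ref{lem caps} and \ref{lem transport}, the vector $(1,-1)$ at $x$ is anchored. Using $v_2$ instead of $v_1$ shows that $(-1,1)$ is anchored. A convex cone with two opposite interior vectors is the whole plane, so $K_x=T_x\HH$.

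Consequently, on a neighbourhood $W$ of $x$, there are realizable fields $Y_1,Y_2,Y_3$ which span $T\HH$ and satisfy $\sum\lambda_iY_i=0$ for some smooth $\lambda_i>0$. A field with compact support in $W$ can be written as $\sum f_iY_i$ with $f_i\in C^\infty_c(W)$. Adding $C\chi\lambda_i$ to $f_i$, for a cutoff function $\chi$ and a large constant $C$, makes all coefficients nonnegative.
\end{proof}

\begin{theorem}\label{thm T}
There is a smooth invariant positive definite tensor $T$ on $X$ such that $\cB T=0$, $T=O(r^{-7})$, and $T\geq cr^{-7}g_0$ near infinity for some $c>0$.
\end{theorem}

\begin{proof}
Let $\gamma_E$ be the Euclidean metric on $\R^3$ and $\cB_E$ its Bianchi operator. The coordinates $x_i$ are harmonic on $X$, and $\langle dx_i,dx_j\rangle=V^{-1}\delta_{ij}$. So (\ref{eq B rules}) gives $\cB(\pi^*P)=V^{-1}\pi^*(\cB_EP)$ for symmetric tensors $P$ on $\R^3$.

Fix $y\in\R^3$ lying over the set $W$ of Proposition \ref{prop corner}, and let $\xi=|x-y|$. Let $\varphi(\xi)>0$ be smooth, constant on an open ball about $y$ containing the poles of $V$, and equal to $\xi^{-7/2}$ for large $\xi$. Then $\cB(\varphi g_0)=d\varphi$. Integrating along rays from $y$, define
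\[
P_1=\xi^{-2}\Big(\int_\xi^\infty\xi^2V\varphi'\,d\xi\Big)(\gamma_E-d\xi^2),\qquad P_2=\xi^{-9/2}(\gamma_E+9\,d\xi^2).
\]
Both tensors are smooth away from $y$. For any function $f$ we have
\[
\cB_E\big(f(\gamma_E-d\xi^2)\big)=\dv(f\,d\xi^2)=\xi^{-2}\partial_\xi(\xi^2f)\,d\xi,
\]
so $\cB_EP_1=-V\,d\varphi$. The tensor $\frac12(\tr P_2)\gamma_E-P_2$ has radial eigenvalue $-4\xi^{-9/2}$ and tangential eigenvalue $5\xi^{-9/2}$. Hence $\cB_EP_2=(18-18)\xi^{-11/2}d\xi=0$.

Since $|P_1|\leq C\xi^{-9/2}$ everywhere, $P_1+C_1P_2\geq0$ for a large constant $C_1$. Let $\chi\geq0$ vanish near $y$ and equal $1$ outside a small ball about $y$. Let $\bar\varphi$ and $\bar P$ be the averages of $\varphi$ and $\chi(P_1+C_1P_2)$ over the group ${\rm O}(2)$ which fixes the axis pointwise. Then $T_1=\bar\varphi g_0+\pi^*\bar P$ is smooth, invariant, and positive definite. It has the required bounds, since $\xi$ and $V^{-1}$ are comparable to $r^2$ at infinity.

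The form $\cB T_1$ is supported over a compact subset of $W$. It is the pullback of an ${\rm O}(2)$-invariant form on $\R^3$, so it comes from $\HH$. By Proposition \ref{prop corner} there is a compactly supported $T_2\geq0$ with $\cB T_2=-\cB T_1$. Take $T=T_1+T_2$.
\end{proof}

\section{\bf Ricci-pinched ALE metrics in dimension four}\label{sec four}

We now realize $T$ as a first variation of the Ricci tensor. The obstructions to doing so on $X$ will be removed by varying the parameters $c$.

\subsection{\bf The linearized equation}
Let $\mathcal N$ be the space of invariant symmetric tensors $k=O(r^{-1})$ on $X$ with $\Delta_Lk=0$. We use the Fredholm theory of \cite{LM85} and \cite{Ba86}, on which the orbifold points have no effect. Together with averaging over the torus it gives the following. If $S=O(r^{-7})$ is invariant and $L^2$-orthogonal to $\mathcal N$, then $\Delta_Lh=S$ has an invariant solution $h=O(r^{-1})$.

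For any solution $h=O(r^{-1})$ of $\Delta_Lh=O(r^{-7})$, the Cartesian components of $h$ have Euclidean Laplacian $O(r^{-7})$, by (\ref{eq g0 exp}). Expanding the Newton potential gives
\begin{equation}\label{eq exp}
h=h_2+h_3+h_4+O(r^{-9/2}),
\end{equation}
where the components of $h_j$ are harmonic and homogeneous of degree $-j$. The same holds for differential forms.

\begin{lemma}\label{lem kernel}
Every $k\in\mathcal N$ is trace-free and divergence-free. If $\int_{E_j}\tr_{E_j}k=0$ for $1\leq j\leq\ell$, then $k=0$.
\end{lemma}

\begin{proof}
Both $\tr k$ and $\cB k$ are annihilated by $\Delta$ and tend to zero, so they vanish by the maximum principle. Write $k=\sum_{a=1}^3\eta_a(\cdot,J_a\cdot)$ with $\eta_a$ anti-self-dual. Since the $J_a$ are parallel, each $\eta_a$ is harmonic for the Hodge Laplacian.

Let $\eta=O(r^{-1})$ be any harmonic anti-self-dual form. By (\ref{eq exp}), $\eta=r^{-2}\eta_0+O(r^{-3})$ with $\eta_0$ constant. Integration by parts gives $d\eta=0$, and this forces $\eta_0=0$. Suppose that $\eta$ is exact. Radial integration from infinity gives a primitive of size $O(r^{-2})$ on the end. It extends to a global primitive, because the end has no real first cohomology. Stokes' theorem then gives $\int|\eta|^2=-\int\eta\wedge\eta=0$. Thus $\eta$ is determined by its cohomology class. In particular $\eta$ is invariant under the torus.

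Since $k$ and the $\eta_a$ are invariant and $\partial_\phi$ rotates $J_2,J_3$, we get $\eta_2=\eta_3=0$. Finally $\int_{E_j}\tr_{E_j}k=2\int_{E_j}\eta_1$, and these periods determine the class of $\eta_1$.
\end{proof}

Fix an invariant partition of unity $\chi_0,\dots,\chi_\ell,\chi_\infty$ on $X$, with $\chi_j\in C_c^\infty(X_j)$ and with $\chi_\infty=0$ near $\bigcup E_j$. For $\alpha\in\R^\ell$ let $c(\epsilon)=(e^{\epsilon\alpha_1},\dots,e^{\epsilon\alpha_\ell})$. For an invariant metric $g$ on $X$ put
\[
\Psi_\epsilon(g)=\chi_\infty g+\sum_{j=0}^\ell\chi_j\,(\Phi_{j,c(\epsilon)}^{-1})^*g .
\]
By (\ref{eq obs}) this metric is $c(\epsilon)$-regular, and its extension to each chart depends smoothly on $\epsilon$. It equals $g$ outside a compact set.

Let $h^\alpha=\partial_\epsilon|_{\epsilon=0}\Psi_\epsilon(g_0)$. On the $j$th chart, with $\alpha_0=\alpha_{\ell+1}=0$,
\begin{equation}\label{eq halpha}
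h^\alpha=(\text{a smooth tensor})-\sum_{i=j,j+1}\alpha_iQ_i,\qquad Q_i=d\theta_i\otimes v_i^\flat+v_i^\flat\otimes d\theta_i.
\end{equation}
Away from the zero set of $v_i$ we have $Q_i=L_{\theta_iv_i}g_0$ locally, so $\cR Q_i=0$ there. Hence $\cR h^\alpha$, computed over $\HH$, extends to a smooth compactly supported tensor $T^\alpha$ on $X$. It satisfies $\cB T^\alpha=0$.

\begin{lemma}\label{lem pairing}
For $k\in\mathcal N$ we have $\int_X\langle T^\alpha,k\rangle=2\pi\sum_j\alpha_j\int_{E_j}\tr_{E_j}k$.
\end{lemma}

\begin{proof}
We compute $\cR Q_i$ as a distribution on a chart. Let $\varrho$ be the distance to $E_i$, and let $e=v_i/|v_i|$. Then $\tr Q_i=2$, $Q_i=2e\otimes e+O(\varrho)$, and
\[
\nabla Q_i=-\frac2\varrho\,e\otimes(d\varrho\otimes e+e\otimes d\varrho)+O(1).
\]
We use $2(\cR h)_{ab}=\nabla^c(\nabla_ah_{bc}+\nabla_bh_{ac}-\nabla_ch_{ab})-\nabla_a\nabla_b\tr h$. For a test tensor $S$, integration by parts on $\{\varrho>\delta\}$ gives
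\[
\int\langle Q_i,\cR^*S\rangle=-\lim_{\delta\to0}\int_{\varrho=\delta}\frac2\varrho\,S(e,e)=-2\pi\int_{E_i}\tr^\perp S,
\]
where $\tr^\perp$ is the trace over the normal plane. Now $h^\alpha$ has compact support, and $\cR^*k=0$ by Lemma \ref{lem kernel}. So (\ref{eq halpha}) yields
\[
0=\int_X\langle h^\alpha,\cR^*k\rangle=\int_X\langle T^\alpha,k\rangle+2\pi\sum_j\alpha_j\int_{E_j}\tr^\perp k.
\]
The lemma follows since $\tr^\perp k=-\tr_{E_j}k$.
\end{proof}

\begin{proposition}\label{prop deform}
There is a $c$-regular metric $g$ with $c_j>\beta_j$ for $1\leq j\leq\ell$ and with $\Rc(g)>0$, which satisfies near infinity
\begin{equation}\label{eq asym}
\Rc(g)=O(r^{-7}),\qquad\Rc(g)\geq C^{-1}r^{-7}g,\qquad g=g_E+g^{(4)}+O(r^{-9/2}),
\end{equation}
where $g^{(4)}$ is homogeneous of degree $-4$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem kernel} and \ref{lem pairing}, the map $\R^\ell\to\mathcal N^*$ given by $\alpha\mapsto\int\langle T^\alpha,\cdot\rangle$ is onto. Let $T$ be as in Theorem \ref{thm T}, and choose $\alpha$ so that $T-T^\alpha$ is orthogonal to $\mathcal N$. Let $h=O(r^{-1})$ be an invariant solution of $\Delta_Lh=-2(T-T^\alpha)$. By (\ref{eq lin}) the form $\cB h$ is harmonic. It decays, so it vanishes. Hence $\cR h=T-T^\alpha$.

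In (\ref{eq exp}) we have $h_2=r^{-2}S$ with $S$ constant. The equation $\cB h=0$ gives $S=\frac12(\tr S)g_E$, so $S=0$. The components of $h_3$ are odd, while $h$ is invariant under $-1$, which lies in the torus. So $h_3=0$.

Put $g_\epsilon=\Psi_\epsilon(g_0+\epsilon h)$. On each chart $\Phi_{j,c(\epsilon)}^*g_\epsilon$ is a smooth family of metrics through $g_0$. The first variation of its Ricci tensor equals $\cR(h+h^\alpha)=T$ over $\HH$, hence everywhere. So its Ricci tensor is $\epsilon T+O(\epsilon^2)$ on compact sets. Near infinity $\Rc(g_\epsilon)=\epsilon T+O(\epsilon^2r^{-10})$. In view of (\ref{eq beta}) and (\ref{eq g0 exp}), we can take $g=g_\epsilon$ for any small $\epsilon>0$.
\end{proof}

\subsection{\bf Removing the cone angles}
On $M$ the metric just constructed has cone angle $2\pi\beta_j/c_j<2\pi$ along the $j$th exceptional sphere. Rounding off such an angle is a standard device. We give the argument in a form which allows the spheres to intersect.

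\begin{lemma}\label{lem smooth}
Let $g$ be $c$-regular with $\Rc(g)>0$. Let $1\leq j\leq\ell$ and $\lambda>1$, and let $c'$ be obtained from $c$ by replacing $c_j$ with $c_j/\lambda$. Then there is a $c'$-regular metric $g'$ with $\Rc(g')>0$ which equals $g$ outside a small neighbourhood of $E_j$.
\end{lemma}

\begin{proof}
Let $\varrho$ be the $g$-distance to $E_j$, which is a function on $\HH$. Given a small $\delta>0$, choose a nonincreasing function $\zeta(\varrho)$ with $\zeta=\log\lambda$ near $0$, $\zeta=0$ for $\varrho\geq\delta$, and $|\varrho\zeta'|+|\varrho^2\zeta''|\leq\delta$. A slowly varying function of $\log\varrho$ will do. Define
\[
g'=g+\big((1+\varrho\zeta')^2-1\big)d\varrho^2+(e^{2\zeta}-1)\,\frac{g(v_j,\cdot)^2}{g(v_j,v_j)} .
\]
This is an invariant metric, and the formula does not depend on a chart.

Cover $E_j$ by two compact discs, one in each of the two charts which meet it. Near one of them, let $y$ be the nearest point projection to $E_j$, and let $u=\varrho^2/2$. Smooth functions which are invariant under $v_j$ are smooth in $(u,y)$. By the Gauss lemma, the two metrics pulled back to the chart are
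\begin{align*}
g&=d\varrho^2+\varrho^2e^{2\omega}(d\theta_j+\varsigma)^2+\gamma,\\
g'&=d\tau^2+f^2e^{2\omega}(d\theta_j+\varsigma)^2+\gamma,\qquad d\tau=(1+\varrho\zeta')\,d\varrho,\quad f=\varrho e^\zeta .
\end{align*}
Here the function $\omega$, the $1$-form $\varsigma$, and the metric $\gamma$ in the $y$ directions are smooth in $(u,y)$, and $\omega(0,y)=0$.

Near $\varrho=0$ we have $d\tau=d\varrho$ and $f=\lambda\varrho$. So $g'$ becomes smooth after the substitution $\theta_j\mapsto\theta_j/\lambda$. Together with (\ref{eq obs}), this shows that $g'$ is $c'$-regular.

Let a dot denote $d/d\tau$. For $0<\varrho\leq\delta$ we have
\[
\dot f=e^\zeta,\qquad K:=-\ddot f/f\geq0,\qquad\dot f/f=1/\varrho,\qquad\dot u=\varrho(1+O(\delta)),\qquad\ddot u=1+O(\delta).
\]
We view $g'$ as a connection-type metric over $\bar g=d\tau^2+\gamma$, with $m=1$, $\nu=fe^\omega$, and $\Omega=d\varsigma$. The terms of (\ref{eq KK}) which contain $\Omega$ are $O(\delta)$. Indeed, $\Omega$ and $\bar\nabla\Omega$ are bounded, while $\nu$ and $\iota_{\bar\nabla\nu}\Omega$ are $O(\varrho)$. The level sets of $\tau$ have second fundamental form $\frac12\dot u\gamma_u$, and the $y$-derivatives of $\omega$ are $O(\varrho^2)$. Hence
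\begin{align*}
\Rc(\bar g)&=\Rc(\gamma)-\tfrac12\gamma_u-\tfrac12(\tr_\gamma\gamma_u)\,d\tau^2+O(\delta),\\
\nu^{-1}\bar\nabla^2\nu&=(3\omega_u-K)\,d\tau^2+\tfrac12\gamma_u+O(\delta).
\end{align*}
The constants do not depend on $\delta$, and the same formulas with $K=0$ hold for $g$. Therefore, in corresponding orthonormal frames,
\[
\Rc(g')=\Rc(g)+\operatorname{diag}(K,K,0,0)+O(\delta).
\]
For small $\delta$ this has a positive lower bound on $\{0<\varrho\leq\delta\}$, and so also on $E_j$.
\end{proof}

We apply Lemma \ref{lem smooth} to the metric of Proposition \ref{prop deform} for $j=1,\dots,\ell$ in turn, with $\lambda=c_j/\beta_j$. The result is $(\beta_1,\dots,\beta_\ell)$-regular, and we obtain

\begin{theorem}\label{thm four}
The manifold $M$ carries a smooth complete torus-invariant metric with $\Rc>0$ which satisfies $(\ref{eq asym})$. In particular this metric is Ricci-pinched and ALE of order $4$.
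\end{theorem}

\begin{remark}
Some restriction on $\Gamma$ is needed. An ALE metric of order $4$ has zero mass. If $q=p-1$, then $\Gamma\subset{\rm SU}(2)$, and Witten's spinor argument (see \cite{Na90}) shows that such a metric on $M$ with $R\geq0$ is Ricci-flat. In the proof above this case is excluded by (\ref{eq beta}).
\end{remark}

\subsection{\bf Cutting off the Ricci curvature}
In this subsection $(Z^n,g)$, $n\geq4$, is any complete manifold which is asymptotic to a Ricci-flat cone and satisfies
\begin{equation}\label{eq hyp}
\Rc(g)>0,\qquad\Rc(g)=O(r^{-a_0})\quad\text{for some }a_0>2n-2 .
\end{equation}
The metric of Theorem \ref{thm four} is an example, with $a_0=7$.

\begin{lemma}\label{lem fatten}
Let $2n-2<a<a_0$, and let $g_1$ be a metric on the end with $g_1-g=o(r^{2-a})$. For small $\eta>0$ there is a metric on $Z$ with $\Rc>0$ which equals $(1-\eta r^{2-a})g_1$ near infinity.
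\end{lemma}

\begin{proof}
Extend $r^{2-a}$ to a smooth function on $Z$. Uniformly for small $\eta$,
\[
\Rc\big((1-\eta r^{2-a})g\big)=\Rc(g)+\eta\big(\cR(-r^{2-a}g_C)+o(r^{-a})\big).
\]
By (\ref{eq power}) this is at least $C^{-1}\eta r^{-a}g$ outside a compact set which does not depend on $\eta$. On that compact set it is positive if $\eta$ is small. Fix such an $\eta$. Passing from $g$ to $g_1$ by a cutoff function on $\{r_*\leq r\leq2r_*\}$ changes the Ricci tensor on $\{r\geq r_*\}$ by $o(r^{-a})$. So positivity persists if $r_*$ is large.
\end{proof}

\begin{theorem}\label{thm cutoff}
Under the assumption $(\ref{eq hyp})$, the manifold $Z$ carries a complete Ricci-pinched metric $g'$ whose Ricci tensor is positive definite on a nonempty bounded open set and vanishes outside it. Moreover $g'-g=o(r^{4-2n})$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem end} in the appendix, there are $a\in(2n-2,a_0)$ and a Ricci-flat metric $g_1$ near infinity with $g_1-g=o(r^{2-a})$. Lemma \ref{lem fatten} gives a metric with $\Rc>0$ which equals $(1-\eta r^{2-a})g_1$ near infinity. We now truncate the conformal factor.

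In the variable $x=r^{4-2n}$ we have
\[
f''+(2n-3)f'/r=(dx/dr)^2f_{xx},\qquad r^{2-a}=x^{\lambda},\quad\lambda=\frac{a-2}{2n-4}>1 .
\]
The tangent line to $x^\lambda$ at $x=1$ vanishes at $1-1/\lambda$. Fix $0<x_1<1-1/\lambda$. Then there is a smooth function $f$ with $f=x^\lambda$ for $x\geq1$, $f=0$ for $x\leq x_1$, $f_{xx}>0$ for $x>x_1$, and $f_{xx}$ nondecreasing near $x_1$. On $[x_1,1]$ it satisfies $0\leq f_x\leq Cf_{xx}$. Let $r_1$ correspond to $x_1$. Since $f'\leq0$, both eigenvalues in (\ref{eq conf}) are positive and uniformly comparable to $|f'|+|f''|$ for $1\leq r<r_1$.

For $r\geq r_*$ replace the metric by
\[
g'=\big(1-\eta\,r_*^{2-a}f(r/r_*)\big)g_1 .
\]
This joins smoothly at $r=r_*$ and is Ricci-flat for $r\geq r_1r_*$. In between we use $\Rc(g_1)=0$, $g_1-g_C=o(1)$, and the formula for a conformal change. They show that the eigenvalues of $\Rc(g')$ are $\eta r_*^{-a}$ times those of (\ref{eq conf}) at $r/r_*$, up to an error $o(1)\,r_*^{-a}(|f'|+|f''|)$ as $r_*\to\infty$. So for large $r_*$ they are positive and uniformly comparable to each other. On the remaining compact part of $Z$ we have $\Rc(g')>0$. Hence $g'$ is Ricci-pinched.
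\end{proof}

This completes the proof of the Main Theorem in dimension $4$.

\section{\bf Ricci-pinched metrics in dimensions $n>4$}\label{sec higher}

In this section $n=4+m$ with $m\geq1$. Put $\theta_+=1/(4n^3)$, and fix $a$ with $6<a<6+\theta_+$.

We first put the end of the metric in Theorem \ref{thm four} into a normal form (compare \cite{BH23}). By (\ref{eq asym}), $\cR g^{(4)}=0$ with respect to $g_E$. Let $g_S$ be the round metric on $S^3/\Gamma$. For a function $f$ and a vector field $Y'$ on $S^3/\Gamma$, the field $Y=r^{-3}f\partial_r+r^{-4}Y'$ satisfies
\[
(L_Yg_E)(\partial_r,\cdot)=-6r^{-4}f\,dr+r^{-3}\big(df-4g_S(Y',\cdot)\big).
\]
So after a change of coordinates we have $g^{(4)}=r^{-2}k$ for a tensor $k$ on $S^3/\Gamma$. Let $\dot\rho(k)$ be the first variation of the Ricci endomorphism of $g_S$ in the direction $k$. The radial, mixed, and tangential parts of $\cR g^{(4)}=0$ give in turn
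\begin{equation}\label{eq k}
\tr k=0,\qquad\dv k=0,\qquad\dot\rho(k)=4k .
\end{equation}
Since $a<13/2$, Lemma \ref{lem fatten} allows us to discard the remainder in (\ref{eq asym}). After a rescaling, which multiplies $k$ by a constant, we get a metric $g$ on $M$ with $\Rc(g)>0$ and
\begin{equation}\label{eq normal}
g=(1-r^{2-a})\big(dr^2+r^2(g_S+r^{-4}k)\big)\quad\text{near infinity}.
\end{equation}
Its Ricci tensor is $\cR(-r^{2-a}g_E)+O(r^{-8})$.

\subsection{\bf Connection-type metrics on bundles over $M$}
There is a smooth function $w_0$ on $M$ with $\Delta_gw_0<0$ which equals $w_\infty=r^{-2}-r^{2-a}$ near infinity. Indeed,
\[
\Delta_gw_\infty=-(a-2)(a-4)r^{-a}+O(r^{-8}),
\]
so $w_\infty$ is decreasing and strictly superharmonic for $r\geq r_*$, if $r_*$ is large. Solve $\Delta_gw_1=-1$ on the compact domain bounded by $\{r=3r_*\}$. For small $\delta>0$, the function $w_\infty(2r_*)+\delta w_1$ is smaller than $w_\infty$ at $r=r_*$ and larger at $r=3r_*$. Join the two functions by a regularized minimum.

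For $\epsilon>0$ put
\[
w=\epsilon w_0,\qquad\tilde g=e^{-m(m+2)w^2/12}g .
\]

\begin{theorem}\label{thm bundles}
Let $P\to M$ be a principal bundle with structure group $T^j\times\R^{m-j}$, where $0\leq j\leq m$. For a suitable connection $\sigma$ and small $\epsilon,\delta>0$, the metric
\begin{equation}\label{eq bundle}
\hat g=e^{-mw}\tilde g+\delta^2e^{2w}\sum_\alpha\sigma_\alpha^2
\end{equation}
on $P$ is complete and Ricci-pinched, and has $\Rc>0$ and bounded curvature. For $P=M\times\R^m$ it has Euclidean volume growth.
\end{theorem}

\begin{proof}
First let $\sigma$ be flat. By (\ref{eq KK}) and the formula for a conformal change, the vertical Ricci eigenvalue is $-e^{mw}\Delta_{\tilde g}w$. The mixed terms vanish, and the horizontal part is
\[
\Rc(\tilde g)+\frac m2(\Delta_{\tilde g}w)\,\tilde g-\frac{m(m+2)}2\,dw^2 .
\]
By (\ref{eq power}), $\cR(-r^{-4}g_E)=24r^{-6}dr^2$ in dimension $4$. Hence
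\[
\Rc(\tilde g)=\Rc(g)+2m(m+2)\epsilon^2r^{-6}dr^2+O(\epsilon^2r^{-8}).
\]
Also $dw^2=4\epsilon^2r^{-6}dr^2+O(\epsilon^2r^{-8})$, so the terms of order $r^{-6}$ cancel. Thus the horizontal part is $\Rc(g)+O(\epsilon r^{-a})$ on the end, and $\Rc(g)+O(\epsilon)$ on compact sets. The vertical eigenvalue is $-\epsilon(1+O(\epsilon))\Delta_gw_0$. For small $\epsilon$ all eigenvalues are positive, and they are comparable to $r^{-a}$ at infinity.

In general $H^2(S^3/\Gamma;\R)=0$, so we can choose $\sigma$ with compactly supported curvature. The additional terms in (\ref{eq KK}) are then $O(\delta)$ and are supported over a compact set. They do not affect the conclusion if $\delta$ is small. Finally $w$ is bounded with all its derivatives. So $\hat g$ is complete with bounded curvature, and on $M\times\R^m$ it is uniformly equivalent to a product metric.
\end{proof}

\subsection{\bf Conical ends for products with Einstein manifolds}
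Now let $N^m$ be closed, connected, and Einstein with positive scalar curvature. Scale it so that $\Rc(g_N)=\kappa g_N$, where $\kappa>0$ will be small. The case $\kappa=0$ stands for flat $\R^m$. On the end we consider metrics
\begin{equation}\label{eq ansatz}
dt^2+b_1(t)^2\big(g_S+s(t)k\big)+b_2(t)^2g_N .
\end{equation}
With $s=0$ this is the ansatz for the Ricci-flat metrics of C. B\"ohm (\cite{Bo99}). Put $(n_1,n_2)=(3,m)$, $\rho_1=2/b_1^2$, $\rho_2=\kappa/b_2^2$, and
\[
L_i=\frac{b_i'}{b_i},\quad H=\sum n_iL_i,\quad|L|^2=\sum n_iL_i^2,\quad S=\sum n_i\rho_i,\quad D=H^2-|L|^2-S .
\]
For $s=0$ the Ricci eigenvalues along the two factors and along $\partial_t$ are
\begin{equation}\label{eq eigen}
T_i=\rho_i-L_i'-HL_i,\qquad T_0=-H'-|L|^2=D+\sum n_iT_i .
\end{equation}

Near infinity, the metric (\ref{eq bundle}) on $M\times\R^m$ has the form (\ref{eq ansatz}) with $s=r^{-4}$ and with certain functions $b_1^0$ and $b_2^0=e^w$. The computation in the proof of Theorem \ref{thm bundles} applies equally with $k=0$. So for these functions $r^aD$, $r^aT_1$, and $r^aT_2$ converge as $r\to\infty$, with respective limits
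\[
6(a-2)+O(\epsilon),\qquad\tfrac12(a-2)(a-6)+O(\epsilon),\qquad\epsilon(a-2)(a-4).
\]
Fix a small $\epsilon$, and define $\theta_i(t)=T_i/D$ by means of $b_1^0,b_2^0$. Then $\theta_i=O(1)$. There are $t_0$ and $\theta_->0$ such that $\theta_-\leq\theta_i\leq\theta_+$ on $[t_0,\infty)$, and such that at $t_0$
\begin{equation}\label{eq region}
D>0,\qquad H>0,\qquad b_1'<2,\qquad b_1H<2(n-1).
\end{equation}

With these fixed functions $\theta_i$, let $b_i^\kappa$ be the solution of
\begin{equation}\label{eq ode}
L_i'=\rho_i-HL_i-\theta_i(t)D,\qquad i=1,2,
\end{equation}
which has the same values and first derivatives as $b_i^0$ at $t_0$. For $\kappa=0$ this solution is $b_i^0$. Let $W$ be the multiple of $b_1^3b_2^m$ with $W(t_0)=1$, so that $W'=HW$.

\begin{lemma}\label{lem ode}
For all small $\kappa\geq0$ the following hold, with $C$ independent of $\kappa$.

\smallskip
\noindent$($i$)$ The solution exists on $[t_0,\infty)$ and satisfies $(\ref{eq region})$ there. Moreover
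\[
C^{-1}W^{-2-1/n^2}\leq D\leq CW^{-2-2(n-2)\theta_-}.
\]

\noindent$($ii$)$ The equation $s''+Hs'=8s/b_1^2$ has a positive solution $s^\kappa$ with $s^\kappa(t_0)=1$ which satisfies
\[
2\leq-b_1s'/s\leq4n,\qquad s/b_1\leq CW^{-1-1/n^2}.
\]

\noindent$($iii$)$ If $\kappa>0$, then $b_i=c_it+o(t)$, where $c_1^2=2/(n-2)$ and $c_2^2=\kappa/(n-2)$.
\end{lemma}

\begin{proof}
(i) From (\ref{eq ode}) and $S'=-2\sum n_i\rho_iL_i$ we obtain
\begin{equation}\label{eq D}
D'=-2\Big(H+\sum n_i\theta_i(H-L_i)\Big)D .
\end{equation}
So $D$ stays positive. Then $H^2=D+|L|^2+S$ shows that $H$ stays positive and that $|L|<H$. By (\ref{eq eigen}), $H'<-|L|^2\leq-H^2/(n-1)$. Thus the $L_i$ are bounded, and the solution exists for all $t\geq t_0$.

Since $H>\sqrt3\,|L_1|$, at a point where $b_1'=2$ we would have
\[
b_1b_1''\leq2-b_1^2L_1(H-L_1)\leq2-4(\sqrt3-1)<0 .
\]
So $b_1'<2$ is preserved. As $(1/H)'\geq1/(n-1)$, the function $2(n-1)/H-b_1$ increases. This proves (\ref{eq region}). The bounds for $D$ follow from (\ref{eq D}), because $H-L_i>0$ and $\sum n_i(H-L_i)=(n-2)H$.

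(ii) The function $y=-b_1s'/s$ has to satisfy
\[
b_1y'=y^2-b_1(H-L_1)y-8,\qquad\text{where }0<b_1(H-L_1)<4(n-1).
\]
The right side is negative at $y=2$ and positive at $y=4n$. So $[2,4n]$ is invariant backwards in $t$. Take the solutions with $y(t_*)=2$, and pass to a limit along a sequence $t_*\to\infty$. This gives a solution with values in $[2,4n]$ on $[t_0,\infty)$. For the corresponding $s$, the function $P=-Ws'=Wys/b_1$ satisfies
\[
\frac{P'}P=-\frac8{b_1y}\leq-\frac H{n(n-1)}\leq-\frac H{n^2}.
\]
Hence $P\leq CW^{-1/n^2}$, which is the last assertion.

(iii) Let $v=W^{1/(n-1)}$. By the inequality of arithmetic and geometric means, $H^2>S\geq c\,v^{-2}$ for some $c=c(\kappa)>0$. So $v'$ has a positive lower bound. Moreover
\begin{equation}\label{eq v}
(n-1)\frac{v''}v=-\Big(|L|^2-\frac{H^2}{n-1}\Big)-T_0\leq0 .
\end{equation}
Hence $v/t$ has a positive limit, and $tH$ is bounded. Since $S<H^2$, both $b_i/t$ are bounded below, and then also above. By (\ref{eq ode}), the functions $\lambda^{-1}b_i(\lambda t)$ subconverge smoothly on $(0,\infty)$ as $\lambda\to\infty$. In any limit $v$ is proportional to $t$. So (\ref{eq v}) gives $L_i=1/t$ and $D=0$, and then (\ref{eq ode}) gives $\rho_i=(n-2)/t^2$. The limit is therefore unique, and (iii) follows.
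\end{proof}

\begin{theorem}\label{thm cone}
The manifold $M\times N$ carries a complete Ricci-pinched metric which is asymptotic to the Ricci-flat cone over $(S^3/\Gamma)\times N$ and satisfies $(\ref{eq hyp})$.
\end{theorem}

\begin{proof}
Along a sequence $\kappa\to0$ the functions $s^\kappa$ converge, smoothly on compact sets, to a positive decaying solution $s^0$ of the equation for $\kappa=0$. In the variable $r$ this equation reads
\[
s_{rr}+\big(3/r+O(r^{-3})\big)s_r=8s/r^2 .
\]
It has a basis of solutions of the forms $r^2(1+o(1))$ and $r^{-4}+O(r^{-6})$. After multiplying all $s^\kappa$ by one constant, we may therefore assume that $s^0=r^{-4}+O(r^{-6})$.

Consider (\ref{eq ansatz}) with the data $(b_1^\kappa,b_2^\kappa,s^\kappa)$, in the region where $s$ is small. The presence of $s$ adds $\frac12s'(1+sk)^{-1}k$ to the shape operator of the level sets of $t$. By (\ref{eq k}), the part of the Ricci endomorphism which is linear in $s$ is
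\[
\tfrac12\big(8s/b_1^2-s''-Hs'\big)k=0 .
\]
The higher order terms are bounded by $C(s^2/b_1^2+s'^2+|ss''|+H|ss'|)$. By Lemma \ref{lem ode} this is at most $CW^{-2-2/n^2}\leq C'W^{-1/n^2}D$, uniformly in $\kappa$. For $s=0$ the Ricci eigenvalues lie in $[\theta_-D,2D]$. Recall that $W$ increases and $s^\kappa$ decreases. It follows that, if $t_1$ is large and then $\kappa$ is small, the Ricci eigenvalues lie in $[\frac12\theta_-D,3D]$ for all $t\geq t_1$.

Define a metric on $M\times N$ as follows. On the compact part bounded by $\{t=t_1\}$ use $e^{-mw}\tilde g+e^{2w}g_N$. For $t\geq2t_1$ use the metric just considered. In between use (\ref{eq ansatz}), interpolating from $(b_1^0,b_2^0,r^{-4})$ to $(b_1^\kappa,b_2^\kappa,s^\kappa)$ by a fixed cutoff function of $t/t_1$.

For $\kappa=0$ the interpolation changes the Ricci tensor in Theorem \ref{thm bundles} by $O(r^{-8})$. So it remains positive if $t_1$ is large. Fix such a $t_1$. Our metric is a warped product over $M$, and its Ricci eigenvalues depend on $N$ only through $m$ and $\kappa$. On the compact part bounded by $\{t=2t_1\}$, the base metric and the warping function converge smoothly as $\kappa\to0$ along our sequence. Hence $\Rc>0$ everywhere for small $\kappa>0$ in the sequence, and the metric is Ricci-pinched.

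By Lemma \ref{lem ode}(ii) and (iii), the metric is asymptotic to the Ricci-flat cone $dt^2+t^2(c_1^2g_S+c_2^2g_N)$, and $W$ is comparable to $t^{n-1}$. The upper bound for $D$ gives $|\Rc|\leq Ct^{-a_0}$ with $a_0>2n-2$. The bounds for the derivatives follow by differentiating (\ref{eq ode}), (\ref{eq D}), and the equation for $s$.
\end{proof}

Theorem \ref{thm cutoff} now applies to $M\times N$, and the proof of the Main Theorem is complete.

\section{Appendix: Correcting a conical end to a Ricci-flat end}

The lemma below was used in Theorem \ref{thm cutoff}. Its proof exploits the fact that $\cB$ is underdetermined elliptic, in the spirit of J. Corvino's work on scalar curvature (\cite{Co00}).

\begin{lemma}\label{lem end}
Let $g_C$ be a Ricci-flat cone of dimension $n\geq4$ over a closed connected manifold. Let $g$ be a metric near infinity with $g-g_C=o(1)$ and $\Rc(g)=O(r^{-a_0})$, where $a_0>n$. For every $a\in(n,a_0)$ outside a discrete set, there is a Ricci-flat metric $g_1$ near infinity with $g_1-g=o(r^{2-a})$.
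\end{lemma}

\begin{proof}
All operators are those of $g_C$. Denote the cone without its tip by $\mathsf C$, and put $\mathsf C^+=\{r>1\}$ and $\mathsf C^-=\{r<1\}$. Fix $s>n$, with conjugate exponent $s'$. For $j\geq0$ let $W^{j,s}_\delta$ have the norm
\[
\sum_{i\leq j}\|r^{i-\delta}\nabla^iu\|_{L^s(r^{-n}d{\rm vol})}.
\]
Let $W^{-1,s}_\delta$ be the dual of the closure of $C_c^\infty$ in $W^{1,s'}_{-n-\delta}$.

For $\delta$ outside a discrete set, $\Delta_L$ on symmetric tensors and $\Delta$ on $1$-forms are isomorphisms $W^{2,s}_\delta(\mathsf C)\to W^{0,s}_{\delta-2}(\mathsf C)$, and likewise for $s'$ (see \cite{LM85}). By duality and interpolation they are also isomorphisms $W^{1,s}_\delta(\mathsf C)\to W^{-1,s}_{\delta-2}(\mathsf C)$, and likewise for $s'$. We take $a$ so that the weights occurring below avoid the discrete set.

\smallskip
\noindent\emph{Step 1.} Let $\mathcal Y=W^{1,s'}_{a+1-n}$. We claim that
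\begin{equation}\label{eq korn}
\|Y\|_{\mathcal Y(\mathsf C^-)}\leq C\|\cB^*Y\|_{W^{0,s'}_{a-n}(\mathsf C^-)} .
\end{equation}
The tensor $\cB^*Y=\delta^*Y-\frac12(\dv Y)g_C$ is pointwise comparable in norm to $\delta^*Y$. On the whole cone the inequality follows from $\Delta=-2\cB\delta^*$. Apply this to a cutoff of $Y$, and apply Korn's inequality on $\{\frac14<r<1\}$. This gives (\ref{eq korn}) with the additional term $C\|Y\|_{L^{s'}(1/4<r<1)}$ on the right. By compactness this term can be dropped if $\mathcal Y(\mathsf C^-)$ contains no nonzero Killing field. A Killing field is a Jacobi field along each ray, so it is affine in $r$ in a parallel frame. Since $a+1-n>1$, it lies in $\mathcal Y(\mathsf C^-)$ only if it vanishes.

\smallskip
\noindent\emph{Step 2.} We claim that for each $T\in W^{0,s}_{-a}(\mathsf C^+)$ there is an $h\in W^{2,s}_{2-a}(\mathsf C^+)$ with
\begin{equation}\label{eq homotopy}
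\cB h=0,\qquad\|h\|\leq C\|T\|,\qquad\|\cR h-T\|\leq C\|\cB T\|_{W^{-1,s}_{-a-1}(\mathsf C^+)} .
\end{equation}
Let $\mathcal E:\mathcal Y(\mathsf C^-)\to\mathcal Y(\mathsf C)$ be a bounded extension operator. By (\ref{eq korn}) and the Hahn-Banach theorem there is a $T^-\in W^{0,s}_{-a}(\mathsf C^-)$ with $\|T^-\|\leq C\|T\|$ and
\[
\int_{\mathsf C^-}\langle T^-,\cB^*Y\rangle=-\int_{\mathsf C^+}\langle T,\cB^*\mathcal EY\rangle\qquad\text{for all }Y\in\mathcal Y(\mathsf C^-).
\]
Let $T'$ equal $T^-$ on $\mathsf C^-$ and $T$ on $\mathsf C^+$. For $Y\in\mathcal Y(\mathsf C)$ put $Y_0=Y-\mathcal E(Y|_{\mathsf C^-})$, which vanishes on $\mathsf C^-$. Then $\int_{\mathsf C}\langle T',\cB^*Y\rangle=\int_{\mathsf C^+}\langle T,\cB^*Y_0\rangle$. Hence $\|\cB T'\|\leq C\|\cB T\|$ in the $W^{-1,s}_{-a-1}$ norms of $\mathsf C$ and $\mathsf C^+$ respectively.

By (\ref{eq lin}), the tensor $T''=T'+2\delta^*\Delta^{-1}\cB T'$ satisfies $\cB T''=0$. Put $h=-2\Delta_L^{-1}T''$. Then $\Delta\cB h=0$, so $\cB h=0$ and $\cR h=T''$. This proves (\ref{eq homotopy}).

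\smallskip
\noindent\emph{Step 3.} Let $\eta>0$ be small. After rescaling we may assume that, on $\mathsf C^+$,
\[
\sum_{i\leq2}r^i|\nabla^i(g-g_C)|\leq\eta^2,\qquad\|\Rc(g)\|_{W^{0,s}_{-a}}\leq\eta^2 .
\]
Suppose that $\tilde g=g+k$ with $\|k\|_{W^{2,s}_{2-a}}\leq\eta$, and that $T=\Rc(\tilde g)$ has norm at most $\eta^2$. By the Sobolev embedding, $|\tilde g-g_C|+r|\nabla\tilde g|\leq C\eta$. The Bianchi identity of $\tilde g$ holds weakly. It expresses $\cB T$ in the form $\nabla*(A_1*T)+A_2*T$ with $|A_1|+r|A_2|\leq C\eta$. So $\|\cB T\|\leq C\eta\|T\|$. For $h$ as in (\ref{eq homotopy}) we obtain
\[
\|\Rc(\tilde g-h)\|\leq\|T-\cR h\|+C\eta\|h\|\leq C\eta\|T\|\leq\tfrac12\|T\| .
\]
We iterate this step, starting from $g$. The norms of the corrections sum to at most $C\eta^2\leq\eta$. In the limit we get $k\in W^{2,s}_{2-a}(\mathsf C^+)$ with $\Rc(g+k)=0$ and $\cB k=0$.

Thus $k$ solves the quasilinear elliptic system
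\[
\Rc(g+k)-\Rc(g)+\delta^*\cB k=-\Rc(g),
\]
whose principal part is close to $-\frac12\Delta$. The weighted norm of $k$ on dyadic annuli tends to zero. Interior Schauder estimates on these annuli show that $k$ is smooth and that $k=o(r^{2-a})$. Take $g_1=g+k$.
\end{proof}

\end{document}
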